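\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ess}{\mathrm{ess}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Ker}{Ker}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
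\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf Paramagnetic inequalities and the binding of\\[2pt]
Pauli and Dirac electrons in arbitrary magnetic fields}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
We prove that no magnetic field, whatever its shape or strength, raises the
ground state energy of a hydrogen-like atom. This holds for the Dirac operator
and for the Pauli operator, and for the latter also with any convex potential.
The paramagnetic conjecture of Hogreve, Schrader, and Seiler on partition
functions, which is false for general potentials, is proved for harmonic ones.
We further show that the ideal electron gas is paramagnetic in every bounded
magnetic field, at all temperatures and chemical potentials. These inequalities
are sharp. As a consequence, neutral atoms and positive ions have infinitely
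many bound states in every magnetic field in the Pauli model, and in every
bounded magnetic field in the no-pair model. The proofs combine an index theorem
with a recent positivity theorem for traces of functions of two matrices.
\end{abstract}

\section{Introduction}

A magnetic field $B=\curl A$ acts on an electron through the operator
$T_A:=\sigma\cdot(-i\nabla+A)$. The non-relativistic and relativistic kinetic
energies are the Pauli and Dirac operators\footnote{We set $\hbar=2m=1$ for
$P_A$ and $\hbar=m=c=1$ for $D_A$. The charge is absorbed in $A$.}
\begin{equation}\label{PD}
P_A:=T_A^2=(-i\nabla+A)^2+\sigma\cdot B\,,\qquad
D_A:=\begin{pmatrix}1&T_A\\T_A&-1\end{pmatrix}.
\end{equation}
Matte and Stockmeyer \cite{MS} developed the spectral theory of many-electron
no-pair Hamiltonians built from $D_A$. To attach an electron to an ion one needs
a state at distance $R$ from the ion whose kinetic energy is much smaller than
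the attraction $1/R$. In \cite{MS} the existence of such states is a hypothesis.
It is verified there, by the methods of Helffer, Nourrigat, and Wang \cite{HNW},
for fields which become weak or slowly varying on a sequence of large balls.
Even a periodic field is in general not of this kind.

Behind this hypothesis lies a basic question: can a magnetic field raise the
energy of an electron? Without spin the ground state energy can only go up, by
the diamagnetic inequality \cite{Si}. With spin, the term $\sigma\cdot B$ works
in the opposite direction. Hogreve, Schrader, and Seiler \cite{HSS} conjectured
that it always prevails, that is,
\begin{equation}\label{HSS}
\tr e^{-t(P_A+V)}\ \ge\ \tr e^{-t(P_0+V)}\,,\qquad t>0\,,
\end{equation}
for all $A$ and $V$. The resulting inequality for ground state energies was
proved by Lieb for constant fields, see \cite{AHS}, and by Avron and Seiler
\cite{ASe} for a further special class of fields. Avron and Simon \cite{ASi}
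then disproved the conjecture with an example based on the Aharonov--Bohm effect.
Their example does not decide the cases of most physical interest: the
hydrogen atom, the harmonic trap, and the free electron gas. As far as we know,
for general $A$ these cases have remained open.

We show that paramagnetism holds in all three. For the hydrogen atom it holds for
the ground state energy, also in Dirac's theory. For harmonic $V$ the full
inequality \eqref{HSS} is true. For the gas we prove that, in any bounded field,
the density of states of $P_A$ gives a larger integral than that of $P_0$ to
every decaying convex function. Thus Pauli paramagnetism outweighs Landau
diamagnetism far beyond the familiar setting of homogeneous fields or linear
response. Our estimates also show that the hypotheses of \cite{MS} on far-away
states are always fulfilled.

The method is to give the electron a second, fictitious spin $\tau$ and to study
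\begin{equation}\label{L0}
L=T_A+i\,\tau\cdot v(x)
\end{equation}
for a vector field $v$. This operator has index one for every $A$. If $e^{-\phi}$
is the non-magnetic ground state and $v=\nabla\phi$, then a zero mode of $L$ is a
trial state for the magnetic problem. It loses nothing when $\phi$ is convex.
For the gas we expand the index of $L$, with $v=bx$, in powers of $b$. The term of
third order is a sum rule for a three-point function of the spin, valid for every
bounded field. We then bound this three-point function sharply by the density of
states.

Several of these ideas have a history. Zero modes and the index of operators
like \eqref{L0} were studied by Jackiw and Rebbi \cite{JR} and Callias \cite{Ca}.
Vafa and Witten \cite{VW} discovered that index theory gives eigenvalue bounds on
closed manifolds which do not depend on the gauge field; their constants are not
sharp in general. The absence of spectral gaps for Dirac operators in odd
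dimensions is known to follow from Roe's coarse index theory \cite{Roe}, so we
claim no novelty for the qualitative part of Corollary~\ref{cor-Weyl}.
Adapting the potential in a Callias operator to a Riccati equation is a device
from scalar curvature geometry \cite{Ce,Ze}. The bound on the three-point
function rests on Hein\"avaara's tracial joint spectral measures \cite{He}, a
far-reaching extension of Stahl's theorem \cite{St}.

\medskip
\noindent{\it Plan of the article.}
Section~\ref{sec-main} states the results. Section~\ref{sec-index} contains the
index theorem and the two inequalities on which everything else depends.
Ground states are treated in Section~\ref{sec-gs}, the trapped gas in
Section~\ref{sec-trap}, the homogeneous gas in Section~\ref{sec-gas}, and
many-electron atoms in Section~\ref{sec-atoms}. The proof of a matrix inequality
is deferred to the appendix.

\medskip
\noindent{\it Notation.}
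On $\CC^4=\CC^2\otimes\CC^2$ the Pauli matrices of the first factor are called
$\sigma_j$ and those of the second $\tau_j$. Operators on $\CC^2$-valued functions
act on the first factor. We write $r=|x|$ and $\hat x=x/r$. The value of a
constant $C$ may change from line to line.

\section{The model and main results}\label{sec-main}

Unless more is required, $A$ is an arbitrary element of
$L^\infty_\loc(\RR^3,\RR^3)$. Then $T_A$ is essentially self-adjoint on
$C_0^\infty(\RR^3,\CC^2)$. For an open set $\Omega$, the Dirichlet Pauli operator
$P_{A,\Omega}$ is defined by the form $\|T_Au\|^2$ on $C_0^\infty(\Omega,\CC^2)$.
Potentials are added in the sense of forms on $C_0^\infty$.

For the Dirac operator $D_A-\nu/r$ with $0<\nu\le1$ we use the variational
definition of the ground state energy from \cite{DES,DEL}. For $\lambda>-1$ let
\[
q_\lambda(u):=\int_{\RR^3}\frac{|T_Au|^2}{1+\lambda+\nu/r}
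+\int_{\RR^3}\Big(1-\lambda-\frac\nu r\Big)|u|^2\,,
\]
and set
\[
\lambda_1(A,\nu):=\inf\big\{\lambda>-1:\ q_\lambda(u)<0
\text{ for some }u\in C_0^\infty(\RR^3,\CC^2)\big\}\,.
\]
This is the first min-max level of $D_A-\nu/r$. It describes the lowest
eigenvalue in the gap as long as that eigenvalue has not reached the lower
continuum, which does happen in very strong fields \cite{DEL}. Without field,
$\lambda_1(0,\nu)=\sqrt{1-\nu^2}$.

\begin{theorem}[Ground state energies]\label{thm-gs}
Let $A\in L^\infty_\loc(\RR^3,\RR^3)$.
\begin{enumerate}
\item[(i)] If $\Omega\subset\RR^3$ is open and convex, $V:\Omega\to\RR$ is convex,
and $\kappa\in\RR$, then
\[
\inf_{\substack{u\in C_0^\infty(\Omega,\CC^2)\\ \|u\|=1}}
\Big\{\|(T_A-\kappa)u\|^2+\int_\Omega V|u|^2\Big\}
\ \le\ \inf\spec(-\Delta_\Omega+V)\,.
\]
\item[(ii)] For $\nu>0$ we have $\inf\spec(P_A-\nu/r)\le-\nu^2/4$.
\item[(iii)] For $0<\nu\le1$ we have $\lambda_1(A,\nu)\le\sqrt{1-\nu^2}$.
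\end{enumerate}
\end{theorem}

The proof is given in Section~\ref{sec-gs}. All three bounds are equalities for
$A=0$, with $\kappa=0$ in (i).

\begin{corollary}\label{cor-Weyl}
Let $A\in L^\infty_\loc(\RR^3,\RR^3)$ and $|\lambda|\ge1$. Every open ball of
radius $R$ contains the support of a normalized $\psi\in C_0^\infty(\RR^3,\CC^4)$
with
\[
\|(D_A-\lambda)\psi\|\le4/R\,.
\]
For $\lambda=1$ the lower components of $\psi$ may be taken to vanish. In
particular, $\spec_\ess(D_A)=(-\infty,-1]\cup[1,\infty)$.
\end{corollary}

\begin{proof}
Let $\kappa=\sqrt{\lambda^2-1}$. The Dirichlet ground state energy of the ball is
$\pi^2/R^2$, so Theorem~\ref{thm-gs}(i) with $V=0$ yields a normalized $u$ with
$\|(T_A-\kappa)u\|\le4/R$. Put $\psi=(a_1u,a_2u)$, where $(a_1,a_2)$ is a unit
eigenvector of $\left(\begin{smallmatrix}1&\kappa\\ \kappa&-1\end{smallmatrix}\right)$
for the eigenvalue $\lambda$. Then $\|(D_A-\lambda)\psi\|=\|(T_A-\kappa)u\|$.
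Finally, $D_A^2\ge1$.
\end{proof}

We turn to traces. Let $\cC$ be the set of convex functions
$\vp:[0,\infty)\to[0,\infty)$ that tend to zero at infinity. They are
automatically non-increasing. Traces of non-negative operators may be infinite.

\begin{theorem}[The trapped gas]\label{thm-trap}
(i) Let $A\in L^\infty_\loc(\RR^3,\RR^3)$ and $V=\sum_{j=1}^3b_j^2x_j^2$ with
$b_j>0$. Then \eqref{HSS} holds:
\[
\tr e^{-t(P_A+V)}\ \ge\ 2\prod_{j=1}^3\frac1{2\sinh(tb_j)}
=\tr e^{-t(P_0+V)}\,,\qquad t>0\,.
\]
(ii) For every $\vp\in\cC$,
\[
\liminf_{b\searrow0}\ \inf_{A\in L^\infty_\loc}\ b^3\tr\vp(P_A+b^2|x|^2)
\ \ge\ \frac18\int_0^\infty\vp(E)\,E^2\,dE\,.
\]
\end{theorem}

This is proved in Section~\ref{sec-trap}. The right side in (ii) is the Weyl term
for $A=0$. In the same way, the right side in the next theorem is the value for
the free gas,
\[
\cN_0(\vp):=\frac2{(2\pi)^3}\int_{\RR^3}\vp(|p|^2)\,dp\,.
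\]

\begin{theorem}[The homogeneous gas]\label{thm-gas}
Let $\Omega\subset\RR^3$ be open, bounded, and non-empty, let $B_0<\infty$, and
let $\vp\in\cC$. Then
\[
\liminf_{\ell\to\infty}\ \inf_A\ \frac{\tr\vp(P_{A,\ell\Omega})}{|\ell\Omega|}
\ \ge\ \cN_0(\vp)\,,
\]
where the infimum runs over all $A\in C^1(\RR^3,\RR^3)$ with $|\curl A|\le B_0$.
\end{theorem}

The proof occupies Section~\ref{sec-gas}.

\begin{example}
(i) The pressure of the ideal electron gas with chemical potential $\mu$ is
obtained from $f(E)=\beta^{-1}\log(1+e^{-\beta(E-\mu)})$, or from $f(E)=(\mu-E)_+$
at zero temperature. Both functions belong to $\cC$. Hence no bounded magnetic
field lowers the pressure.

(ii) The same holds for the ideal relativistic no-pair gas. Let
$\Lambda_A^+=\id_{(0,\infty)}(D_A)$ and $\vp(E)=f(\sqrt{1+E})$, which again
belongs to $\cC$. By \eqref{PD} the two diagonal blocks of $\Lambda^+_Af(D_A)$
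add up to $\vp(P_A)$. Jensen's inequality, applied in an eigenbasis of
$P_{A,\ell\Omega}$, therefore gives
\[
\tr\big(\id_{\ell\Omega}\,\Lambda_A^+f(D_A)\,\id_{\ell\Omega}\big)
=\tr\big(\id_{\ell\Omega}\,\vp(P_A)\,\id_{\ell\Omega}\big)
\ge\tr\vp(P_{A,\ell\Omega})\,.
\]

(iii) Convexity cannot be replaced by monotonicity. In a constant field of
strength $B$, the number of states per volume below $E=2B$ is $E^{3/2}/(4\pi^2)$.
Without field it is $E^{3/2}/(3\pi^2)$.
\end{example}

Finally we consider interacting electrons. Fix nuclei with charges $Z_y>0$ at the
points $y$ of a finite set, and put $Z=\sum_yZ_y$ and $U(x)=\sum_yZ_y/|x-y|$. Let
\[
H_N(A):=\sum_{j=1}^N\big(P_A^{(j)}-U(x_j)\big)+\sum_{i<j}\frac1{|x_i-x_j|}
\]
act on antisymmetric functions. It is bounded below, because $A$ is bounded near
the nuclei. We write $E_N(A)$ for the bottom of its spectrum and set $E_0(A)=0$.

\begin{theorem}[Pauli atoms]\label{thm-Pauli}
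Let $N<Z+1$. There are numbers $c_1,c_2,\ldots>0$, depending only on $N$ and the
nuclei, such that the following holds for every $A\in L^\infty_\loc(\RR^3,\RR^3)$.
The essential spectrum of $H_N(A)$ is contained in $[E_{N-1}(A),\infty)$. There
are infinitely many eigenvalues below $E_{N-1}(A)$, and the $k$-th of them is at
most $E_{N-1}(A)-c_k$.
\end{theorem}

In particular, the ionization energy has a positive lower bound that is
independent of the field.

For the no-pair model assume $e^2Z_y<1$ for all $y$. Let $V=-e^2U$, which is the
Furry picture, or add to it Hartree and exchange terms as allowed by
\cite[Hypothesis~2]{MS}. Choose $e_0\in(-1,1)$ in the resolvent set of the
distinguished realization of $D_A+V$. The no-pair Hamiltonian $H_N^{\rm np}$ is
the Friedrichs extension of the compression of
\[
\sum_{j=1}^N\big(D_A^{(j)}-e^2U(x_j)\big)+\sum_{i<j}\frac{e^2}{|x_i-x_j|}
\]
to the $N$-th antisymmetric power of $\Ran\id_{[e_0,\infty)}(D_A+V)$. Let
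$E_N^{\rm np}$ be the bottom of its spectrum, and $E_0^{\rm np}=0$.

\begin{theorem}[No-pair atoms]\label{thm-np}
Let $A\in C^1(\RR^3,\RR^3)$ be polynomially bounded and let $\curl A$ be bounded.
Then $\spec_\ess(H_N^{\rm np})=[E_{N-1}^{\rm np}+1,\infty)$. If $N\le Z$, then
$H_N^{\rm np}$ has infinitely many eigenvalues below its essential spectrum.
\end{theorem}

Theorems~\ref{thm-Pauli} and~\ref{thm-np} are proved in Section~\ref{sec-atoms}.

\begin{remark}
Theorem~\ref{thm-np} takes its many-body analysis, and with it the boundedness
of $B$, from \cite{MS}. What is new is that nothing else is assumed about the
field. We do not prove Theorem~\ref{thm-gas} for unbounded fields, nor
\eqref{HSS} for general convex $V$.
\end{remark}

\section{An index theorem and two inequalities}\label{sec-index}

\subsection{The index}

Let $M=\mathrm{diag}(b_1,b_2,b_3)$ with $b_j>0$. We call a vector field
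{\em admissible} if it has the form $v(x)=Mx+v_0(x)$ for such an $M$ and some
$v_0\in L^\infty(\RR^3,\RR^3)$. For $\kappa\in\RR$ let $L$ be the closure of
\[
T_A-\kappa+i\,\tau\cdot v\qquad\text{on }C_0^\infty(\RR^3,\CC^4)\,.
\]
The next lemma is a version of Callias' theorem \cite{Ca}. We include a proof,
since we impose no condition on $A$ at infinity.

\begin{lemma}\label{le-index}
Let $v$ be admissible. Then $L^*L$ and $LL^*$ have discrete spectrum, and
$\dim\Ker L-\dim\Ker L^*=1$. If $v_0=0$ and $\kappa=0$, then
\begin{equation}\label{square}
L^*L=K+Y\,,\qquad LL^*=K-Y\,,
\end{equation}
where $K:=P_A+|Mx|^2$ and $Y:=\sum_jb_j\sigma_j\tau_j$.
\end{lemma}

\begin{proof}
Let $\mathbf L$ be the symmetric $2\times2$ block operator with off-diagonal
entries $T_A-\kappa\mp i\tau\cdot v$. Its principal part is elliptic with constant
coefficients, and its other coefficients are locally bounded. So every vector in
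the domain of its adjoint belongs to $H^1_\loc$. Cutting off and mollifying such
a vector shows that $\mathbf L$ is essentially self-adjoint on $C_0^\infty$. We
pass to the closure, whose entries are $L^*$ and $L$.

Suppose first that $v_0=0$ and $\kappa=0$. As $i[T_A,x_j]=\sigma_j$ and
$(\tau\cdot v)^2=|v|^2$, \eqref{square} holds in the sense of forms on
$C_0^\infty$, which is a core. Let $\mathbf L_s$ be the operator with $sA$ in
place of $A$, $0\le s\le1$, and put $R_s=(\mathbf L_s-i)^{-1}$. By \eqref{square},
\begin{equation}\label{tail}
\|\id_{\{|x|>\rho\}}R_s\|\le C/\rho\,,\qquad \rho\ge1\,,
\end{equation}
with $C$ independent of $s$. Since $R_s$ maps into $H^1_\loc$, it is compact.
Let $\chi$ be a cut-off function equal to $1$ for $|x|\le\rho$, supported in
$|x|\le2\rho$, with $|\nabla\chi|\le C/\rho$. Then
\[
\|\chi R_s-R_{s'}\chi\|=\|R_{s'}(\mathbf L_{s'}\chi-\chi\mathbf L_s)R_s\|
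\le C/\rho+|s-s'|\,\|\chi A\|_\infty\,.
\]
Together with \eqref{tail} this shows that $R_s$ is norm continuous in $s$. The
terms $\kappa$ and $v_0$ are bounded, so they too can be switched on continuously
in the norm resolvent sense.

The non-zero eigenvalues of $L^*L$ and $LL^*$ agree, with multiplicities. Hence,
for any $\ve>0$, the index is the difference between their numbers of eigenvalues
in $[0,\ve]$. It is therefore constant along our deformation, and we may compute
it for $A=0$, $v_0=0$, $\kappa=0$. In this case $K$ is a harmonic oscillator with
ground state energy $b_1+b_2+b_3$. The matrices $\sigma_j\tau_j$ commute, and their
joint eigenvalues are $(-1,-1,-1)$ and the three permutations of $(-1,1,1)$. Thus
$K+Y$ has a one-dimensional kernel, while $K-Y\ge2\min_jb_j>0$.
\end{proof}

The pairing of the non-zero eigenvalues also gives the McKean--Singer identity
\begin{equation}\label{MS}
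\tr F(K+Y)-\tr F(K-Y)=F(0)\,,
\end{equation}
whenever the traces converge absolutely. If $b_1=b_2=b_3=b$, then $Y=-bW$, where
\begin{equation}\label{def-W}
W:=-\sigma\cdot\tau\,,\qquad \spec(W)=\{-1,3\}\,.
\end{equation}

\subsection{Trial states}

\begin{proposition}\label{prop-trial}
Let $v$ be admissible and let $w>0$ be bounded and measurable. Assume that $G:=wv$
belongs to $W^{1,1}_\loc$ and that its Jacobian matrix is symmetric and
non-negative almost everywhere. Then, for all $A\in L^\infty_\loc$ and
$\kappa\in\RR$,
\[
\inf_{\substack{u\in C_0^\infty(\RR^3,\CC^2)\\ \|u\|=1}}
\Big\{\int w\,|(T_A-\kappa)u|^2+\int\big(w|v|^2-\dv G\big)|u|^2\Big\}\le0\,.
\]
\end{proposition}

\begin{proof}
Let $\psi\in C_0^\infty(\RR^3,\CC^4)$. The matrix $\tau\cdot G$ commutes with
$\sigma_j$ and with $\sigma\cdot A-\kappa$. An integration by parts in the mixed
term therefore gives
\[
\int w|L\psi|^2=\int w|(T_A-\kappa)\psi|^2+\int w|v|^2|\psi|^2
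+\sum_{j,k}\int\partial_jG_k\,\langle\psi,\sigma_j\tau_k\psi\rangle_{\CC^4}\,.
\]
At a given point let $g_a\ge0$ be the eigenvalues of the Jacobian and $e_a$ its
orthonormal eigenvectors. Then
\[
\sum_{j,k}\partial_jG_k\,\sigma_j\tau_k=\sum_ag_a(\sigma\cdot e_a)(\tau\cdot e_a)
\ge-\sum_ag_a=-\dv G\,.
\]
Write $\psi=(u_1,u_2)$ with respect to the second factor of $\CC^2\otimes\CC^2$,
and let $Q$ be the form in the statement. We have shown that
$Q(u_1)+Q(u_2)\le\|w\|_\infty\|L\psi\|^2$. By Lemma~\ref{le-index} the kernel of
$L$ is non-trivial. So there are normalized $\psi\in C_0^\infty$ with
$\|L\psi\|$ arbitrarily small.
\end{proof}

\subsection{A trace inequality}\label{ssec-trace}

Let $H$ and $X$ be hermitian matrices. Denote the eigenvalues of $H$ by $E_a$, and
the entries of $X$ in an orthonormal eigenbasis of $H$ by $X_{ab}$. For
continuous $\vp$ put $m_0(\vp):=\tr\vp(H)$ and, for $n\ge1$,
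\begin{equation}\label{def-m}
m_n(\vp):=\sum_{a_1,\ldots,a_n}X_{a_1a_2}X_{a_2a_3}\cdots X_{a_na_1}
\int\vp(s_1E_{a_1}+\dots+s_nE_{a_n})\,ds\,.
\end{equation}
Here $ds$ is the uniform probability measure on $\{s_j\ge0,\ \sum_js_j=1\}$.
For smooth $F$ the usual perturbation formula reads
\begin{equation}\label{deriv}
m_n(F^{(n)})=\frac{d^n}{ds^n}\Big|_{s=0}\tr F(H+sX)\,.
\end{equation}
The next lemma says that, on convex functions, the $m_n$ behave like the moments
of a positive measure. It is proved in Appendix~\ref{app}.

\begin{lemma}\label{le-moment}
Let $-1\le X\le3$. Let $\vp$ be convex and tend to zero at infinity on a
half-line $[E_*,\infty)\supset\spec(H)$, and assume that it is continuous. If the
polynomial $\sum_np_ny^n$ is non-negative on $[-1,3]$, then
$\sum_np_nm_n(\vp)\ge0$.
\end{lemma}

The polynomials $3^n\pm y^n$ give $|m_n(\vp)|\le3^nm_0(\vp)$ for such $\vp$.
Now let $\vp$ and $\psi$ be smooth, tend to zero at infinity, and satisfy
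$|\vp''|\le\psi''$ on $[E_*,\infty)$. Applying the last bound to the convex
functions $\psi\pm\vp$ we obtain
\begin{equation}\label{domination}
|m_n(\vp)|\le3^n\,m_0(\psi)\,.
\end{equation}

We use these bounds in the following setting. Let $K\ge0$ be a self-adjoint
operator with discrete spectrum in $L^2(\Omega,\CC^2)$, and let $\Pi$ project onto
the span of its first $k$ eigenvectors. Take for $H$ and $X$ the compressions of
$K$ and $W$ to $(\Ran\Pi)\otimes\CC^2$. We call this a {\em truncation} of $K$.
By \eqref{def-W} it satisfies $-1\le X\le3$.

\begin{proposition}\label{prop-cubic}
For every truncation of $K$ we have $m_1=0$ and, for continuous $\vp\in\cC$,
\[
m_3(\vp)\le12\,\tr\vp(K)\,.
\]
The trace on the right is taken in $L^2(\Omega,\CC^2)$.
\end{proposition}

\begin{proof}
We have $X=-\sum_j(\Pi\sigma_j\Pi)\tau_j$, and $H$ acts trivially on the second
spin. Since $\tr\tau_j=0$, it follows that $m_1(\vp)=\tr(\vp(H)X)=0$. Clearly
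$m_0(\vp)\le2\tr\vp(K)$. By convexity and $\tr\tau_j\tau_k=2\delta_{jk}$,
\begin{align*}
m_2(\vp)&\le\sum_{a,b}|X_{ab}|^2\,\frac{\vp(E_a)+\vp(E_b)}2=\tr\big(\vp(H)X^2\big)\\
&=2\sum_j\tr\big(\vp(K)(\Pi\sigma_j\Pi)^2\big)\le6\tr\vp(K)\,.
\end{align*}
The polynomial $(3-y)(1+y)^2=3+5y+y^2-y^3$ is non-negative on $[-1,3]$. So
Lemma~\ref{le-moment} gives $m_3\le3m_0+5m_1+m_2\le12\tr\vp(K)$.
\end{proof}

\section{Ground state energies}\label{sec-gs}

In each part of Theorem~\ref{thm-gs} the natural choice of $v$ in
Proposition~\ref{prop-trial} is minus the logarithmic gradient of the
non-magnetic ground state. We have to modify it so that it becomes admissible.

\begin{proof}[Proof of Theorem~\ref{thm-gs}(i)]
Let $E>\inf\spec(-\Delta_\Omega+V)$. There is a bounded, open, convex set
$\Omega_0$ with $\overline{\Omega_0}\subset\Omega$ on which the Dirichlet ground
state energy $E'$ of $-\Delta+V$ is less than $E$. Put $\ve:=(E-E')/2$.

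The positive ground state $u_0$ on $\Omega_0$ is log-concave, by a theorem of
Brascamp and Lieb \cite[Theorem~6.1]{BL}. It is $C^2$ in $\Omega_0$, because $V$
is locally Lipschitz, and it tends to zero at $\partial\Omega_0$. Thus
$\phi:=-\log u_0$ is convex, tends to $+\infty$ at the boundary, and satisfies
\[
|\nabla\phi|^2-\Delta\phi=V-E'\,.
\]
For $\delta>0$ and $x\in\RR^3$ let $y=y(x)\in\Omega_0$ be the unique minimizer of
$\phi(y)+|x-y|^2/(2\delta)$. Then $x=y+\delta\nabla\phi(y)$, and $y(x)$ is $C^1$
by the inverse function theorem. Set
\[
v(x):=\nabla\phi(y(x))=\frac{x-y(x)}\delta\,.
\]
This field is admissible, since $\Omega_0$ is bounded. Its Jacobian is
$\phi''(1+\delta\phi'')^{-1}$, evaluated at $y(x)$. This matrix is symmetric,
non-negative, and bounded above both by $\phi''$ and by $1/\delta$. Hence
\begin{equation}\label{Udelta}
U_\delta:=|v|^2-\dv v\ \ge\
\max\Big\{V(y)-E',\ \frac{|x-y|^2}{\delta^2}-\frac3\delta\Big\}\,.
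\end{equation}
Choose smooth real functions with $\chi^2+\tilde\chi^2=1$ such that
$\chi\in C_0^\infty(\Omega)$ equals $1$ in a neighbourhood of
$\overline{\Omega_0}$. For small $\delta$ we claim that
\begin{equation}\label{pointwise}
(V-E)\chi^2+|\nabla\chi|^2+|\nabla\tilde\chi|^2+\ve\le U_\delta
\qquad\text{on }\RR^3\,.
\end{equation}
If $|x-y(x)|\ge\delta^{1/4}$, this follows from the second bound in
\eqref{Udelta}, because the left side is bounded. Otherwise $\chi=1$ near $x$ and
$V(x)\le V(y)+\ve$, so it follows from the first bound.

By Proposition~\ref{prop-trial} with $w=1$ there is a normalized $u\in C_0^\infty$
with $\|(T_A-\kappa)u\|^2+\int U_\delta|u|^2<\ve$. The IMS formula
\[
\|(T_A-\kappa)\chi u\|^2+\|(T_A-\kappa)\tilde\chi u\|^2
=\|(T_A-\kappa)u\|^2+\int\big(|\nabla\chi|^2+|\nabla\tilde\chi|^2\big)|u|^2
\]
and \eqref{pointwise} give $\|(T_A-\kappa)\chi u\|^2+\int(V-E)|\chi u|^2<0$.
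In particular $\chi u\ne0$, and the infimum in (i) is less than $E$.
\end{proof}

In the remaining two parts $G=g(r)\hat x$, where $g\ge0$ is Lipschitz and
non-decreasing. Such a field lies in $W^{1,1}_\loc$. Its Jacobian is symmetric
with eigenvalues $g',g/r,g/r\ge0$.

\begin{proof}[Proof of Theorem~\ref{thm-gs}(ii)]
Take $w=1$ and $g=\max\{\nu/2,br\}$ with $b>0$. Then $|v|^2-\dv v=g^2-g'-2g/r$.
This equals $\nu^2/4-\nu/r$ where $br<\nu/2$, and it is at least $\nu^2/4-3b$
elsewhere. Proposition~\ref{prop-trial} gives
$\inf\spec(P_A-\nu/r)\le-\nu^2/4+3b$. Now let $b\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-gs}(iii)]
Let $\gamma=\sqrt{1-\nu^2}$ and $\gamma<\lambda<1$. Take
$w=(1+\lambda+\nu/r)^{-1}$ and $v=G/w$. We shall find $g$ and $\eta>0$ such that
$v$ is admissible and
\[
w|v|^2-\dv G\ge1-\lambda-\nu/r+\eta\,.
\]
Proposition~\ref{prop-trial} then yields some $u$ with $q_\lambda(u)<0$, so that
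$\lambda_1(A,\nu)\le\lambda$, which suffices. The required inequality is
\begin{equation}\label{Riccati}
g'+\frac{2g-\nu(1+g^2)}r+(1-\lambda)-(1+\lambda)g^2\le-\eta\,.
\end{equation}
The number $g_0:=\nu/(1+\gamma)\le1$ satisfies
\[
2g_0=\nu(1+g_0^2)\,,\qquad
(1-\lambda)-(1+\lambda)g_0^2=-(\lambda-\gamma)(1+g_0^2)<0\,.
\]
The function $2g-\nu(1+g^2)$ is strictly increasing on $[0,g_0]$. Hence we can
pick $g_1\in(0,g_0)$ and $a,\eta>0$ with
\[
(1-\lambda)-(1+\lambda)g_1^2=-2\eta\,,\qquad
2g-\nu(1+g^2)\le-a\quad\text{for }0\le g\le g_1\,.
\]
Put $r_0:=a/(2+2\eta)$, choose $0<b<\min\{\eta/3,g_1/r_0\}$, and define
\[
g(r):=\begin{cases}
\max\{0,\ g_1+\frac a2\log(r/r_0)\}\,,&r\le r_0\,,\\
g_1\,,&r_0\le r\le g_1/b\,,\\
br\,,&r\ge g_1/b\,.
\end{cases}
\]
In these three regions the left side of \eqref{Riccati} is at most
$1-a/(2r)$, $-2\eta$, and $3b-2\eta$, respectively. Each of these is at most
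$-\eta$. Finally, $v$ vanishes near the origin and $v-(1+\lambda)bx$ is bounded.
So $v$ is admissible.
\end{proof}

\section{The trapped gas}\label{sec-trap}

\begin{proof}[Proof of Theorem~\ref{thm-trap}(i)]
Let $K=P_A+|Mx|^2$. We may assume that $\mathcal Z:=\tr e^{-tK}$, the trace in
$L^2(\RR^3,\CC^2)$, is finite. Apply \eqref{MS} with $F(E)=e^{-tE}$ and expand
both terms in Dyson series. The even orders cancel, and we get
\begin{align*}
1=2\sum_{n\text{ odd}}\frac{(-t)^n}{n!}\sum_{j_1,\ldots,j_n}
&b_{j_1}\cdots b_{j_n}\,\tr(\tau_{j_1}\cdots\tau_{j_n})\\
&\times\int\tr\big(\sigma_{j_1}e^{-s_1tK}\cdots\sigma_{j_n}e^{-s_ntK}\big)\,ds\,,
\end{align*}
with $ds$ as in \eqref{def-m}. By H\"older's inequality for Schatten norms, the
last trace has modulus at most $\mathcal Z$. For odd $n$, the trace of
$\tau_{j_1}\cdots\tau_{j_n}$ vanishes unless each of the three indices occurs an
odd number of times. In that case it has modulus $2$. Therefore
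\[
1\le4\mathcal Z\sum_{n_1,n_2,n_3\text{ odd}}\ \prod_{j=1}^3\frac{(tb_j)^{n_j}}{n_j!}
=4\mathcal Z\prod_{j=1}^3\sinh(tb_j)\,.\qedhere
\]
\end{proof}

Here and in the next section we use a simple approximation. Every
$\vp_0\in\cC$ can be written as $\vp_0(E)=\int(\mu-E)_+\,d\vp_0'(\mu)$ for $E>0$.
Truncate the measure $d\vp_0'$, shift it slightly to the left, and mollify it.
This exhibits $\vp_0$ as a pointwise limit on $(0,\infty)$ of smooth convex
functions $\vp$ on $\RR$ with the following properties: $\vp\le\vp_0$ on
$[0,\infty)$, and $\vp$ vanishes on $[\mu,\infty)$ for some $\mu>0$ with
$\vp_0(\mu)>0$. We call these functions {\em regular minorants} of $\vp_0$.

\begin{proof}[Proof of Theorem~\ref{thm-trap}(ii)]
Let $\vp$ be a regular minorant of $\vp_0\in\cC$. Let $F$ satisfy $F'''=\vp$ and
vanish for large $E$. Then $F(0)=-\frac12\int_0^\infty\vp(E)E^2\,dE$. Choose a
smooth $\psi$ with $\psi''\ge|\vp^{(4)}|$ on $[-1,\infty)$ that vanishes on
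$[\mu',\infty)$, where $\mu'$ is so close to $\mu$ that $\vp_0(\mu')>0$. Then
\begin{equation}\label{psi-phi}
\psi(E-3b)\le C\vp_0(E)\,,\qquad E\ge0\,,
\end{equation}
for all small $b$.

Take a truncation of $K=P_A+b^2|x|^2$ and put $h(s):=\tr F(H+sX)$. By
\eqref{deriv} and Proposition~\ref{prop-cubic},
\[
h'(0)=0\,,\qquad h'''(0)=m_3(\vp)\le12\tr\vp_0(K)\,.
\]
Let $|s|\le b\le1/3$. Apply \eqref{deriv} and \eqref{domination}, with $n=5$ and
the function $\vp''$, to the pair $H+sX$, $X$. Since $H+sX\ge H-3b$ and $\psi$ is
non-increasing on $[-1,\infty)$, \eqref{psi-phi} gives
\[
|h^{(5)}(s)|\le3^5\tr\psi(H+sX)\le C\tr\vp_0(K)\,.
\]
Taylor's formula now yields
\[
h(b)-h(-b)\le\big(4b^3+Cb^5\big)\tr\vp_0(K)\,,
\]
where $C$ depends neither on $A$ nor on the truncation.

As the rank of the truncation tends to infinity, the eigenvalues of $H\pm bX$
decrease to those of $K\pm bW$, by the min-max principle. Only finitely many of
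the latter contribute to the trace of $F$. So, by \eqref{MS}, the left side
converges to $-F(0)$. We obtain
\[
(1+Cb^2)\,b^3\tr\vp_0(K)\ge\frac18\int_0^\infty\vp(E)E^2\,dE\,.
\]
Let $b\to0$, and then let $\vp\to\vp_0$, using Fatou's lemma.
\end{proof}

\section{The homogeneous gas}\label{sec-gas}

Throughout this section $A\in C^1(\RR^3,\RR^3)$ and $|B|\le B_0$, and all limits
are uniform in such $A$. We abbreviate $K_\ell:=P_{A,\ell\Omega}$. The first step
is the sum rule announced in the introduction.

\begin{lemma}[Sum rule]\label{le-sum}
For every $t>0$,
\[
\lim_{\ell\to\infty}\frac1{|\ell\Omega|}\,\frac{d^3}{ds^3}\Big|_{s=0}
\tr e^{-t(K_\ell+sW)}=-3\,(t/\pi)^{3/2}\,.
\]
\end{lemma}

\begin{proof}
Let $(\omega_u)_{0\le u\le t}$ be a Brownian bridge from $0$ to $0$ for the
generator $\Delta$. For $x\in\RR^3$ and $s\in\CC$ define the random variable
\[
\Gamma_x(s):=e^{-i\int A(x+\omega)\circ d\omega}\ \tr_{\CC^4}
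\mathcal T\exp\Big(-\int_0^t\big(\sigma\cdot B(x+\omega_u)+sW\big)\,du\Big)\,,
\]
where $\mathcal T\exp$ is the time-ordered exponential. It is entire in $s$, and
$|\Gamma_x(s)|\le4e^{t(B_0+3|s|)}$. Moreover $\Gamma_x'(0)=0$, because
$\tr\tau_j=0$.

We use the Feynman--Kac--It\^o formula for the heat kernel; see \cite{BHL}. The
bounded matrix potential is included by a Dyson expansion. For real $s$ the
formula gives
\begin{align}
\tr e^{-t(K_\ell+sW)}&=(4\pi t)^{-3/2}\int_{\ell\Omega}
\EE\big[\id_{\{x+\omega\subset\ell\Omega\}}\,\Gamma_x(s)\big]\,dx\,,\label{FK1}\\
\tr e^{-t(P_A+b^2|x-y|^2+sW)}&=(4\pi t)^{-3/2}\int_{\RR^3}
\EE\big[e^{-b^2\int_0^t|x-y+\omega_u|^2du}\,\Gamma_x(s)\big]\,dx\,.\label{FK2}
\end{align}
Put $c(x):=(4\pi t)^{-3/2}\,\EE[\Gamma_x'''(0)]$. This function is bounded by a
constant depending only on $t$ and $B_0$.

By \eqref{MS}, applied to a translate of $A$, the value of \eqref{FK2} at $s=-b$
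exceeds its value at $s=b$ by exactly $1$. On the other hand,
\[
\Gamma_x(-b)-\Gamma_x(b)=-\tfrac13b^3\,\Gamma_x'''(0)+O(b^5)\,.
\]
Substitute $z=b(x-y)$. By Jensen's inequality,
\[
e^{-\int_0^t|z+b\omega_u|^2du}\le e^{-t|z+b\bar\omega|^2}\,,\qquad
\bar\omega:=\frac1t\int_0^t\omega_u\,du\,,
\]
and the integral of the right side over $z$ is $(\pi/t)^{3/2}$. Thus the term
$O(b^5)$ contributes $O(b^2)$. The same majorant and the generalized dominated
convergence theorem give
\[
\int_{\RR^3}\EE\,\Big|e^{-\int_0^t|z+b\omega_u|^2du}-e^{-t|z|^2}\Big|\,dz
\longrightarrow0\,,\qquad b\to0\,.
\]
Altogether,
\[
1=-\frac{b^3}3\int_{\RR^3}e^{-tb^2|x-y|^2}c(x)\,dx+o(1)\,,\qquad b\to0\,,
\]
uniformly in $y$ and $A$. In terms of the probability density
$g_b(x)=(t/\pi)^{3/2}b^3e^{-tb^2|x|^2}$, this says that
$g_b*c\to-3(t/\pi)^{3/2}$ uniformly.

For fixed $b$ we have $\|g_b*\id_{\ell\Omega}-\id_{\ell\Omega}\|_1=o(\ell^3)$.
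As $c$ is bounded, the mean values of $c$ and $g_b*c$ over $\ell\Omega$ differ by
$o(1)$. So the mean value of $c$ over $\ell\Omega$ tends to $-3(t/\pi)^{3/2}$.
Finally, differentiate \eqref{FK1} three times at $s=0$. Dropping the indicator
function changes the result by $o(\ell^3)$, because $\Omega$ is open. What
remains is $\int_{\ell\Omega}c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-gas}]
Write $f_t(E):=e^{-tE}$. For a truncation of $K_\ell$, \eqref{def-m} becomes
\[
m_3(f_t)=\int\tr\big(Xe^{-s_1tH}Xe^{-s_2tH}Xe^{-s_3tH}\big)\,ds\,.
\]
As the rank tends to infinity, this converges by H\"older's inequality to the
same expression with $K_\ell$ and $W$ in place of $H$ and $X$. That expression is
$(-t)^{-3}$ times the derivative in Lemma~\ref{le-sum}. For each $\ell$ and $A$ we
fix a truncation for which the error is at most $1$ for all integers
$1\le t\le\ell$. From now on $m_3$ refers to this truncation. Since
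$\cN_0(f_t)=\frac14(\pi t)^{-3/2}$, Lemma~\ref{le-sum} gives
\begin{equation}\label{exp-limit}
\lim_{\ell\to\infty}\frac{m_3(f_t)}{|\ell\Omega|}=3(\pi t)^{-3/2}=12\,\cN_0(f_t)\,,
\qquad t\in\NN\,.
\end{equation}

Let $\vp$ be a regular minorant of $\vp_0\in\cC$, and let $\ve>0$. The function
$e^E\vp''(E)$ is a continuous function of $e^{-E}\in[0,1]$. By the Weierstrass
theorem there is a finite linear combination $\vp_\ve$ of $f_1,f_2,\ldots$ with
\[
|\vp''-\vp_\ve''|\le\ve f_1\qquad\text{on }[0,\infty)\,.
\]
Integrating twice from infinity gives $|\vp-\vp_\ve|\le\ve f_1$. By
\eqref{domination} and \eqref{FK1},
\[
|m_3(\vp-\vp_\ve)|\le54\,\ve\tr e^{-K_\ell}\le C\ve\,|\ell\Omega|\,.
\]
Since $\ve$ is arbitrary, \eqref{exp-limit} extends to $\vp$. That is,
$m_3(\vp)/|\ell\Omega|\to12\,\cN_0(\vp)$. By Proposition~\ref{prop-cubic},
\[
\liminf_{\ell\to\infty}\ \inf_A\ \frac{\tr\vp_0(K_\ell)}{|\ell\Omega|}
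\ge\lim_{\ell\to\infty}\frac{m_3(\vp)}{12\,|\ell\Omega|}=\cN_0(\vp)\,.
\]
Letting $\vp\to\vp_0$ and using Fatou's lemma completes the proof.
\end{proof}

\section{Existence of eigenvalues}\label{sec-atoms}

With Theorem~\ref{thm-gs}(i) in hand, Zhislin's classical argument \cite{Zh} can
be carried out with constants that do not involve the field.

\begin{proof}[Proof of Theorem~\ref{thm-Pauli}]
Let $h_N$ be the form of $H_N(A)$. We drop $A$ from the notation. All constants
in this proof, and all conditions that $\rho$ be large, are independent of $A$.

\smallskip\noindent{\it Step 1: the essential spectrum.}
Let $\theta\in C_0^\infty(\RR^3,[0,1])$ equal $1$ for $|x|\le1/2$ and vanish for
$|x|\ge1$. Divide the functions $\prod_j\theta(x_j/\rho)$ and
$1-\theta(x_j/\rho)$, $1\le j\le N$, by the square root of the sum of their
squares. This gives $\chi_0,\chi_1,\ldots,\chi_N$ with $\sum_j\chi_j^2=1$ and
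$\sum_j|\nabla\chi_j|^2\le C/\rho^2$.

Let $\Psi\in C_0^\infty$ be antisymmetric and normalized. For $j\ge1$, the
function $\chi_j\Psi$ is antisymmetric in the variables other than the $j$-th.
On its support $U(x_j)\le C/\rho$, if $\rho$ is large. Dropping $P_A^{(j)}$ and
the repulsion terms that involve $x_j$, we get
$h_N(\chi_j\Psi)\ge(E_{N-1}-C/\rho)\|\chi_j\Psi\|^2$. The IMS formula yields
\begin{equation}\label{IMS}
h_N(\Psi)\ge h_N(\chi_0\Psi)+(E_{N-1}-C/\rho)\big(1-\|\chi_0\Psi\|^2\big)-C/\rho^2\,.
\end{equation}
On the bounded set $\{\max_j|x_j|<\rho\}$ the Dirichlet realization of $H_N$ has
discrete spectrum. Hence $h_N(\chi_0\Psi)\ge E_{N-1}\|\chi_0\Psi\|^2$ for $\Psi$
in a subspace of finite codimension. Letting $\rho\to\infty$ we find
$\inf\spec_\ess(H_N)\ge E_{N-1}$.

\smallskip\noindent{\it Step 2: localization.}
Suppose that $E_N\le E_{N-1}-c$ with $c>0$ independent of $A$. Choose $\Psi$ with
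$h_N(\Psi)\le E_N+\rho^{-2}$. For large $\rho$, \eqref{IMS} gives
\[
\big(h_N(\chi_0\Psi)-E_N\|\chi_0\Psi\|^2\big)
+\frac c2\big(1-\|\chi_0\Psi\|^2\big)\le C/\rho^2\,.
\]
Both terms on the left are non-negative. So $\Phi=\chi_0\Psi/\|\chi_0\Psi\|$ is
supported in $\{\max_j|x_j|\le\rho\}$ and satisfies $h_N(\Phi)\le E_N+C/\rho^2$.

\smallskip\noindent{\it Step 3: induction on $N$.}
If $N\ge2$, the induction hypothesis and Step~2 provide such a state $\Phi$ for
$N-1$ electrons. If $N=1$, let $\Phi=1$. Put $R=\rho^{3/2}$. By
Theorem~\ref{thm-gs}(i) there is a normalized $u\in C_0^\infty$ with
$\|T_Au\|\le4/\rho$, supported in a ball of radius $\rho$ whose center has
distance $R$ from the origin.

Let $\Psi_\rho$ be the normalized antisymmetrization of $\Phi\otimes u$. The $N$
terms of the antisymmetrization have disjoint supports. So, for large $\rho$,
\[
h_N(\Psi_\rho)\le E_{N-1}+\frac C{\rho^2}-\frac{Z-N+1}R+\frac{C\rho}{R^2}
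\le E_{N-1}-\frac{Z-N+1}{2R}\,.
\]
Fix a large $\rho_0$ and put $\rho_k=4^k\rho_0$. The functions $\Psi_{\rho_k}$
have mutually disjoint supports. The min-max principle and Step~1 give the
assertion with $c_k=(Z-N+1)/(2\rho_k^{3/2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-np}]
We use Theorems~2.7 and~2.9 of \cite{MS}, in the numbering of the arXiv version
of March 2008. For the present potentials and for bounded $B$ they state the
following. The essential spectrum equals $[E^{\rm np}_{N-1}+1,\infty)$ if (a)
below holds. For $N\le Z$ there are infinitely many eigenvalues below it if (b)
holds as well.
\begin{enumerate}
\item[(a)] For every $\lambda\ge1$ there are normalized $\psi_n\in C_0^\infty$
whose supports leave every bounded set and for which
$\|(D_A-\lambda)\psi_n\|\to0$.
\item[(b)] There are $\delta\in(0,1/N)$, radii $R_n\ge1$ with $R_{n+1}\ge2R_n$,
and normalized $\psi_n\in C_0^\infty$ with vanishing lower components such that
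$\psi_n$ is supported in $\{R_n<|x|<(1+\delta/2)R_n\}$ and
$\|(D_A-1)\psi_n\|=O(1/R_n)$.
\end{enumerate}
These are Hypotheses~4(i) and~5(iii) of \cite{MS}. Take $\delta=1/(2N)$ and
$R_n=2^n$. The shell in (b) contains an open ball of radius $\delta R_n/4$.
Corollary~\ref{cor-Weyl}, applied to these balls, gives both (a) and (b).
\end{proof}

\appendix
\section{Proof of Lemma~\ref{le-moment}}\label{app}

For a continuous function $f$ vanishing near $0$ put
\[
(\cH f)(x):=\int_0^1f(xt)\,\frac{1-t}t\,dt\,.
\]
We need the following special case of the main theorem of \cite{He}.

\begin{theorem}[Hein\"avaara]
For every pair of hermitian matrices $S,X$ of the same size there is a positive
measure $\mu$ on $\RR^2$ such that, for all such $f$ and all $\alpha,\beta\in\RR$,
\begin{equation}\label{Hein}
\tr(\cH f)(\alpha S+\beta X)=\int_{\RR^2}f(\alpha a+\beta y)\,d\mu(a,y)\,.
\end{equation}
\end{theorem}

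If $F$ is smooth and vanishes near $0$, then $F=\cH f$ for $f(x)=x\,(xF(x))''$.
This follows from the identity $x(\cH f)(x)=\int_0^x(x-u)f(u)u^{-1}du$.

\begin{proof}[Proof of Lemma~\ref{le-moment}]
By \eqref{def-m}, $m_n(\vp)$ depends only on the restriction of $\vp$ to the convex
hull of $\spec(H)$, and it does so continuously in the supremum norm. We may
therefore assume that $\vp$ is smooth and convex on $\RR$ and vanishes on
$[C_0,\infty)$, for some $C_0>\|H\|$.

Let $c$ be large, and let $\mu_c$ be the measure associated with $S=c-H$ and $X$.
For $\Theta>0$ and $f(x)=(x-\Theta)_+$, the function $\cH f$ vanishes on
$(-\infty,\Theta]$. Inserting this $f$ in \eqref{Hein} shows that $\mu_c$ is
carried by $\{a\le c+C_0,\ -1\le y\le3\}$. It also shows that $\mu_c$ is finite on
$\{a\ge1\}$.

Let $F_n$ be the $n$-th antiderivative of $\vp$ that vanishes on $[C_0,\infty)$.
Apply \eqref{Hein} with $\cH f=F_n(c-\cdot\,)$, $\alpha=1$, and $\beta=-s$. The
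left side is $\tr F_n(H+sX)$. Differentiating $n$ times at $s=0$ and using
\eqref{deriv}, we obtain
\begin{equation}\label{rep}
m_n(\vp)=\int y^n\big[a^2\vp''-2(n+1)\,a\,\vp'+n(n+1)\,\vp\big]\,d\mu_c(a,y)\,.
\end{equation}
Here $\vp$ and its derivatives are evaluated at $c-a$. Only the strip
$\{|a-c|\le C_0\}$ contributes to the integral.

Next choose a smooth convex $\psi$ that vanishes for large arguments and satisfies
$\psi''\ge1$ on $[-C_0,C_0]$. Use \eqref{rep} for $\psi$ with $n=0$. Both $a^2\psi''$
and $-2a\psi'$ are non-negative, and the left side, $\tr\psi(H)$, does not depend
on $c$. Hence the strip has $\mu_c$-measure $O(c^{-2})$. Inserting this in
\eqref{rep} gives
\[
\sum_np_n\,m_n(\vp)=\int\Big(\sum_np_ny^n\Big)a^2\,\vp''(c-a)\,d\mu_c(a,y)+O(1/c)\,.
\]
The integral is non-negative and the left side is independent of $c$. The lemma
follows as $c\to\infty$.
\end{proof}

\end{document}
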